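\documentclass{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand\HH{\mathbb H}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\bS{\mathbb S}
\newcommand\cC{\mathcal C}
\newcommand\cL{\mathcal L}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\AdS{\mathrm{AdS}}

\begin{document}

\begin{abstract}
We prove a positive energy theorem for maximal initial data of eleven dimensional supergravity which are asymptotic to a Freund--Rubin vacuum $\AdS_4\times K^7$, where $K$ has a Killing spinor, or to $\AdS_7\times\bS^4$. The data may be large and may have any topology compatible with the spin structure, and the energy vanishes only for the vacuum. The theorem holds for both signs of the flux. It therefore covers the skew-whiffed vacua, which have no supersymmetry and whose non-perturbative stability has been an open question. The proof descends along minimal hypersurfaces to the positive mass theorem on the Ricci-flat cone over $K$.
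\end{abstract}

\title[Positive energy without supersymmetry]{Positive energy without supersymmetry in eleven dimensional supergravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The bosonic fields of eleven dimensional supergravity~\cite{CJS} are a Lorentzian metric $\mathbf g$ and a 4-form $F$, subject to
\begin{equation}\label{sugra}
\Ric(\mathbf g)=\tfrac12F^2-\tfrac16|F|^2\mathbf g,\qquad d*F=-\tfrac12F\wedge F,\qquad dF=0 .
\end{equation}
Here $F^2(X,Y)=\langle\iota_XF,\iota_YF\rangle$. The basic solutions are the Freund--Rubin vacua $\AdS_4\times K^7$ and $\AdS_7\times K^4$, with $K$ a compact Einstein manifold~\cite{FR}. Kantor~\cite{Kan} and Zhu~\cite{Zhu} studied the Riemannian form of \eqref{sugra} near $\HH^7\times\bS^4$ as a boundary problem on an edge manifold. Their work concerns a small neighborhood of the vacuum.

We consider a global question. Can a solution with the same behavior at infinity, possibly large and of different topology, have energy less than or equal to that of the vacuum? Such solutions are what a vacuum decays into. Examples in other backgrounds are Witten's bubble of nothing~\cite{Wit82} and its anti-de Sitter version~\cite{HOP}.

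For a supersymmetric vacuum, they should be excluded by Witten's spinor argument~\cite{Wit81,GHW,Hull}. Giri, Martucci and Tomasiello~\cite{GMT} carried this out in eleven dimensions, with a formal treatment of the solvability of the Witten equation. Without supersymmetry the expectation is the opposite: Ooguri and Vafa~\cite{OV} conjecture that every such anti-de Sitter vacuum is unstable.

The oldest test case is given by the \emph{skew-whiffed} vacua, obtained from a supersymmetric $\AdS_4\times K^7$ by reversing the sign of $F$. Duff, Nilsson and Pope~\cite{DNP84,DNP86} showed that this destroys all supersymmetry, apart from the case of the round sphere, and that linear stability survives. Non-perturbative stability has remained open. The skew-whiffed squashed seven-sphere is singled out in~\cite{KN} as a candidate for which no instability is known, and it is shown in~\cite{GMT} that the natural modifications of the spinor argument fail for skew-whiffed vacua. Positive energy without supersymmetry is known in lower dimensional effective theories~\cite{Bou,EN}, and decay through probe branes can be excluded in some cases by calibrations~\cite{MT}. To our knowledge it was not known for any non-supersymmetric anti-de Sitter vacuum of the full theory \eqref{sugra}. In this paper we prove it, for maximal initial data, for the skew-whiffed vacua.

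\subsection{The constraint equations}
Let $M$ be a spacelike hypersurface with metric $g$ and second fundamental form $\Theta$, and let $B$ and $D$ be the pull-backs of $F$ and $*F$. The equations \eqref{sugra} imply
\begin{equation}\label{constraints}
R_g+(\tr\Theta)^2-|\Theta|^2=\tfrac12|B|^2+\tfrac12|D|^2,\qquad dB=0,\qquad dD=-\tfrac12B\wedge B .
\end{equation}
We will not need the momentum constraint. The data are \emph{maximal} if $\tr\Theta=0$, which includes the time-symmetric case. A wedge product of orthonormal covectors has norm one, and $\Delta=\tr\nabla^2$.

\subsection{Edge metrics and the energy}
We treat $\AdS_{m+1}\times K^q$ for $(m,q)=(3,7)$ and $(6,4)$ together. Put $p=m-1$, $n=m+q$ and $\ell=(q-1)/m$. In both cases
\begin{equation}\label{magic}
\frac1m+\frac1{q-1}=\frac12,\qquad\text{equivalently}\qquad m(q-1)=2(n-1).
\end{equation}
Let $(K,g_K)$ be closed, connected and oriented, with $\Ric=(q-1)g_K$, volume form $\Vol_K$ and volume $|K|$. Write $G$ for the $q$-form among $B$ and $D$. The Freund--Rubin data live on $\HH^m\times K$. They are
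\[
b=g_{\HH}+\ell^2g_K,\qquad G_0=m\ell^q\Vol_K,
\]
with $\Theta$ and the other form equal to zero. Then $|G_0|=m$ and $R_b=m^2/2$. The metric $b$ is an edge metric in the sense of~\cite{Maz}, with fibre $K$.

Let $V_0,\dots,V_m$ be the Minkowski coordinates on the hyperboloid $\HH^m$, and put $\rho=V_0$. Every $V$ in their span satisfies $\nabla^2V=Vg_\HH$. We call $V=V_0-\sum\omega_iV_i$ \emph{null} if $\sum\omega_i^2=1$. A null $V$ equals $1/x$ in suitable upper half space coordinates $(x,y)$.

\begin{definition}\label{asympt}
Let $(M,g)$ be a complete, connected, oriented $n$-manifold without boundary, with a $q$-form $G$. It is \emph{asymptotically Freund--Rubin} if the complement of a compact set is identified with $\{\rho>\rho_0\}\subset\HH^m\times K$ so that, for some $\tau>m/2$, the differences $h=g-b$ and $\gamma=G-G_0$ satisfy
\[
|h|+|\nabla h|+|\nabla^2h|+|\gamma|+|\nabla\gamma|=O(\rho^{-\tau}),
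\]
and if $\rho\,\big(\big|R_g-\frac12|G|^2\big|+|dG|\big)$ is integrable. For a solution of \eqref{constraints} we also require that $\Theta$, the other form and its first derivative be $O(\rho^{-\tau})$. The integrability condition is then automatic.
\end{definition}

We may assume $\tau<m$, and we extend $\rho$ to $M$ with $1\le\rho\le\rho_0$ on the compact set. The energy is the usual flux integral~\cite{AD,CH}, computed with respect to $b$:
\begin{equation}\label{energy}
\begin{gathered}
E(V)=\lim_{\Lambda\to\infty}\int_{\{\rho=\Lambda\}}U(V,h)(\nu),\\
U(V,h)=V(\dv h-d\tr h)+(\tr h)\,dV-h(\nabla V,\cdot).
\end{gathered}
\end{equation}
The limit exists by Lemma~\ref{linear}. We write $E_i=E(V_i)$.

\subsection{Killing spinors}
Our assumption on the internal space is that one of the following holds.
\begin{enumerate}
\item[(K1)] $K$ is the round sphere $\bS^q$.
\item[(K2)] $M$ is spin, and the spin structure induced on $K$ carries a nonzero real Killing spinor.
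\end{enumerate}
Neither condition refers to the orientation of $K$, which is what fixes the sign of $G_0$. By~\cite{Bar}, condition (K2) gives a parallel spinor on the Ricci-flat cone
\[
\cC=(0,\infty)\times K,\qquad g_\cC=dr^2+r^2g_K .
\]
For $q=4$ it forces $K=\bS^4$. For $q=7$ the examples include the squashed sphere and all simply connected Sasaki--Einstein and nearly parallel $G_2$ manifolds.

\subsection{Main theorem}

\begin{theorem*}
Let $(M,g,\Theta,B,D)$ be a maximal, asymptotically Freund--Rubin solution of \eqref{constraints}, and assume \textup{(K1)} or \textup{(K2)}. Then
\[
E_0\ge\sqrt{E_1^2+\dots+E_m^2}\,.
\]
If $E_0=0$, then the data are isometric to the Freund--Rubin data.
\end{theorem*}

\begin{corollary}
Let $K^7$ be simply connected, with a real Killing spinor, and not the round sphere. For both signs of the flux, and so in particular for the vacuum $\AdS_4\times K$ without supersymmetry, every maximal asymptotically Freund--Rubin data set on a spin manifold has $E_0>0$, except the vacuum itself.
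\end{corollary}

This follows because $K$ has only one spin structure. Semiclassical tunnelling produces nontrivial time-symmetric data of zero energy, so the corollary excludes it within Definition~\ref{asympt}, whatever the topology or symmetry of the bubble. For $\AdS_7\times\bS^4$ and $\AdS_4\times\bS^7$ the theorem needs no spin structure.

\begin{remark}
We do not treat non-maximal data. The condition $\tau>m/2$ selects the faster decay for each Kaluza--Klein mode strictly above the Breitenlohner--Freedman bound, so the alternative boundary conditions in $\AdS_4$ are not covered. The result is classical. It says nothing about the $1/N$ effects discussed in~\cite{BR}, and so it does not disprove the quantum conjecture of~\cite{OV}.
\end{remark}

The obstacle to a spinor proof is the source $B\wedge B$ in \eqref{constraints}, which cancels in the Weitzenb\"ock formula for only one sign of the flux. On an 8-plane, however, $|B\wedge B|\le|B|^2$ holds regardless of signs. We therefore postpone the use of spinors until we have reached a submanifold of dimension $q+1$. From data with negative energy we construct a manifold with ends $\cC\times T^p$, one of which has mass less than its charge. We remove the $p$ circles one at a time by minimal hypersurfaces. What remains is an asymptotically conical manifold with a weight and a $q$-form. By \eqref{magic}, the conformal Laplacian has exactly enough gradient term to absorb both, and we contradict the positive mass theorem on $\cC$.

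Several ingredients have predecessors. The descent is that of Schoen and Yau~\cite{SY79b}, in the weighted form used for instance in~\cite{BH}. It was applied to ends with torus fibres, without flux, in~\cite{CLSZ}. Passing to a periodic problem goes back to~\cite{Loh,ACG}. For the treatment of a charge through the divergence of a vector field, compare~\cite{Oro,Rau} and the references there. The case of equality uses a variational argument as in~\cite{SY79a,HJM} and an observation from~\cite{HPW}.

In section~\ref{sec2} we reduce the constraints to one inequality and cut the data off near infinity. Section~\ref{sec3} proves the inequality between mass and charge. Section~\ref{sec4} deduces that the energy is nonnegative, and section~\ref{sec5} treats zero energy. The appendices contain the linear analysis and the curvature computations.

\section{The constraint inequality}\label{sec2}

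\subsection{The flux density}
\begin{definition}
For a $q$-form $G$ on a Riemannian manifold of dimension at least $q+1$, let
\[
P=P(g,G)=\max_\Pi\Big(\tfrac12|G_\Pi|^2+|(dG)_\Pi|\Big),
\]
where $\Pi$ runs over the $(q+1)$-planes at a point and the subscript denotes restriction.
\end{definition}

The function $P$ is locally Lipschitz and does not increase on restriction to a submanifold. It equals $\frac12|G|^2$ if $G$ is closed and decomposable. Under a conformal change,
\begin{equation}\label{Ptheta}
P_\theta:=e^\theta P(e^\theta g,G)=\max_\Pi\Big(\tfrac12e^{-(q-1)\theta}|G_\Pi|^2+e^{-(q-1)\theta/2}|(dG)_\Pi|\Big),
\end{equation}
which is nonincreasing in $\theta$.

\begin{lemma}\label{algebra}
For a solution of \eqref{constraints}, put $B'=B$ if $q=7$ and $B'=0$ if $q=4$. Then $P\le\frac12|G|^2+\frac12|B'|^2$ with respect to every metric on $M$. In particular, maximal data satisfy $R_g\ge P(g,G)$.
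\end{lemma}
\begin{proof}
If $q=4$ then $dG=0$. If $q=7$, orient an 8-plane $\Pi$ and split $B_\Pi$ into self-dual and anti-self-dual parts $B^\pm$. Then $|(dG)_\Pi|=\frac12\big||B^+|^2-|B^-|^2\big|\le\frac12|B|^2$.
\end{proof}

\subsection{Linearization}
Let $\gamma_0$ be the coefficient of $\ell^q\Vol_K$ in $\gamma$, and let $\bar\gamma_0$ be its average over the fibres $K$.

\begin{lemma}\label{linear}
For small $(h,\gamma)$ and $V$ in the span of the $V_i$,
\begin{equation}\label{lin}
V\big(R_{b+h}-\tfrac12|G_0+\gamma|^2_{b+h}\big)=\dv U(V,h)-mV\gamma_0+V\mathcal Q,
\end{equation}
with $|\mathcal Q|\le C(|h|^2+|\nabla h|^2+|\nabla^2h|^2+|\gamma|^2)$. On an asymptotically Freund--Rubin manifold, $\rho\bar\gamma_0$ is integrable and the limit \eqref{energy} exists.
\end{lemma}
\begin{proof}
The linear part of the left side of \eqref{lin} is
\[
\dv U+\big\langle\nabla^2V-(\Delta V)b-V\Ric_b+\tfrac12VG_0^2,\,h\big\rangle-mV\gamma_0 .
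\]
The tensor paired with $h$ is a multiple of $Vb$ on each factor. The multiple is $1-m+(m-1)=0$ on $\HH^m$. It is $-m-\frac{m^2}{q-1}+\frac{m^2}2$ on $K$, which vanishes by \eqref{magic}.

By Stokes' theorem, $|d\bar\gamma_0|$ is bounded by a multiple of the fibre average of $|dG|$. Also $\bar\gamma_0\to0$. Along each ray $\rho=\cosh s$, Fubini's theorem gives
\[
\int_{s_0}^\infty|\bar\gamma_0|\cosh s\,\sinh^{m-1}s\,ds\le\frac1m\int_{s_0}^\infty|\partial_s\bar\gamma_0|\sinh^ms\,ds .
\]
So $\rho\bar\gamma_0$ is integrable. The function $\rho^{1-2\tau}$ is integrable too. Integrating \eqref{lin} over shells now shows that the limit exists.
\end{proof}

\subsection{Cutting off the data}
Fix a smooth function $\chi\colon\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{proposition}\label{cutoff}
Let $(M,g,G)$ be asymptotically Freund--Rubin and let $V$ be null. For large $\Lambda$ there are $(g_\Lambda,G_\Lambda)$, equal to $(g,G)$ for $\rho\le\Lambda$ and to $(b,G_0)$ for $\rho\ge2\Lambda$, which satisfy the decay estimates of Definition~\ref{asympt} uniformly, such that
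\[
\int_{\{\Lambda\le\rho\le2\Lambda\}}V\big(R_{g_\Lambda}-P(g_\Lambda,G_\Lambda)\big)\ge-E(V)-o(1)\qquad\text{as }\Lambda\to\infty .
\]
\end{proposition}
\begin{proof}
Inverting the Laplacian of $K$ on each fibre gives a $(q-1)$-form $\Xi$ along the fibres with
\[
d_K\Xi=(\gamma_0-\bar\gamma_0)\ell^q\Vol_K,\qquad|\Xi|+|\nabla\Xi|=O(\rho^{-\tau}).
\]
With $\chi=\chi(\rho/\Lambda)$, put $g_\Lambda=b+\chi h$ and $G_\Lambda=G_0+\chi\gamma+d\chi\wedge\Xi$. The coefficient of $\ell^q\Vol_K$ in $G_\Lambda-G_0$ is $\chi\gamma_0$. Lemma~\ref{linear} gives
\begin{equation}\label{shell}
\int_{\{\Lambda\le\rho\le2\Lambda\}}V\big(R_{g_\Lambda}-\tfrac12|G_\Lambda|^2\big)=-E(V)+o(1).
\end{equation}
Moreover
\[
dG_\Lambda=\chi\,dG+d\chi\wedge(\gamma-d\Xi)=\chi\,dG+\bar\gamma_0\,d\chi\wedge\ell^q\Vol_K+\Psi,
\]
where $|\Psi|\le C\Lambda^{-\tau}$ and every component of $\Psi$ has at least two indices along $\HH^m$.

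Given $\Pi$, define $t\ge0$ by $|(G_0)_\Pi|_b^2=m^2(1-t^2)$. Then $1-t^2$ is the product of the squared cosines of the principal angles between $TK$ and $\Pi$. So $\Pi$ contains $q$ orthonormal vectors whose components along $\HH^m$ have length at most $t$. It follows that $|\Psi_\Pi|\le Ct\Lambda^{-\tau}$.

On the other hand, the part of $G_\Lambda$ orthogonal to $\bigwedge^q\Pi$ has norm at least $mt-C\Lambda^{-\tau}$. Thus $|(G_\Lambda)_\Pi|^2\le|G_\Lambda|^2-\frac12m^2t^2+C\Lambda^{-2\tau}$. Maximizing over $t$, we obtain on the shell
\[
P(g_\Lambda,G_\Lambda)\le\tfrac12|G_\Lambda|^2+C\big(|dG|+|\bar\gamma_0|+\Lambda^{-2\tau}\big).
\]
The integral of $V$ times the last term tends to zero, and we conclude from \eqref{shell}.
\end{proof}

\section{Mass and charge of brane manifolds}\label{sec3}

\subsection{Brane manifolds}\label{branes}
Let $0\le k\le p$ and $j=p-k$. On a manifold of dimension $q+1+k$ with a function $w$, the \emph{weight}, put
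\[
R_w=R-2\Delta w-\tfrac{j+1}j|\nabla w|^2 .
\]
If $j=0$ we take $w=0$ and $R_w=R$.

An \emph{end of level $k$} is a set $\{r>r_0\}\times T^k\subset\cC\times T^k$. Here $T^k=\RR^k/\ZZ^k$ has coordinates $y_1,\dots,y_k$ and a metric $g_T$ which is a constant multiple of $|dy|^2$. We write $f=O_i(r^s)$ if $|\nabla^lf|=O(r^{s-l})$ for $l\le i$, with respect to $g_\cC+g_T$, and we define $o_i$ likewise. Elliptic estimates at scale $r$ are always applied on the cover $\cC\times\RR^k$.

Put $f_\alpha=\alpha r^{1-q}-r^{1/2-q}$. The \emph{model} with parameters $(\alpha,\beta,Q)$ is
\begin{equation}\label{model}
g=e^{f_\alpha}g_\cC+e^{f_\beta}g_T,\qquad w=\tfrac j2f_\beta+\text{const},\qquad G=(q-1)Q\Vol_K .
\end{equation}
Its \emph{charge} is $Q$ and its \emph{mass} is $\mu=q\alpha+p\beta$. The term $r^{1/2-q}$ is included so that, by Lemma~\ref{conformal},
\begin{equation}\label{slack}
R_w-P\ge C^{-1}r^{-q-3/2}\qquad\text{for large }r.
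\end{equation}

\begin{definition}
A \emph{brane manifold of level $k$} is a complete, connected, oriented manifold $(N,g,w,G)$ of dimension $q+1+k$, with a smooth map $y\colon N\to T^k$, such that:
\begin{enumerate}
\item outside a compact set, $N$ consists of finitely many models \eqref{model}, on each of which $y$ is the projection;
\item $R_w>P$ everywhere;
\item either $K=\bS^q$, or $N$ is spin and in each end the spin structure induced on $K$ has a real Killing spinor.
\end{enumerate}
\end{definition}

\begin{proposition}\label{BPS}
Every end of a brane manifold satisfies $\mu\ge|Q|$.
\end{proposition}

The proof is by induction on $k$. We first show that ends which are close to models can be made exact. Let $\|T\|_\Lambda=\sum_{i\le2}\Lambda^i\sup|\nabla^iT|$, with the supremum taken over $\Lambda\le r\le4\Lambda$.

\begin{lemma}\label{glue}
Fix finitely many models $(\alpha_i,\beta_i,Q_i)$ and $\varepsilon>0$. There is $\delta>0$ such that the following holds for all large $\Lambda$. Let $(N_0,g,w,G)$ be compact with $R_w>P$, and let a collar of $\partial N_0$ consist of the pieces $\{\Lambda\le r\le4\Lambda\}$ of some of these ends. Suppose that on the collar $G$ agrees with the models, and that $g$ and $w$ differ from them by at most $\delta\Lambda^{1-q}$ in $\|\cdot\|_\Lambda$. Then $N_0\cup\{r\ge4\Lambda\}$ has a metric and weight with $R_w>P$ whose ends are the models $(\alpha_i+\varepsilon,\beta_i+\varepsilon,Q_i)$.
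\end{lemma}
\begin{proof}
Interpolate over $2\Lambda\le r\le3\Lambda$ between the given data and the models. There $R_w-P\ge-C\delta\Lambda^{-q-1}$. For $r\le2\Lambda$ we still have $R_w>P$, and for $r\ge3\Lambda$ we have \eqref{slack}.

Choose a smooth function $\kappa(t)$ with $\kappa=0$ for $t\le1$, $\kappa'>0$ on $(1,4)$, $\kappa=q-1$ for $t\ge4$, and $\kappa\le C\kappa'$ on $[1,3]$. Put
\[
\theta=\varepsilon\Lambda^{1-q}\int_{r/\Lambda}^\infty t^{-q}\kappa(t)\,dt .
\]
This function is positive, constant for $r\le\Lambda$, and equal to $\varepsilon r^{1-q}$ for $r\ge4\Lambda$. Replace $(g,w)$ by $(e^\theta g,w+j\theta/2)$. By \eqref{Ptheta} and \eqref{confformula}, $e^\theta$ times the new value of $R_w-P$ exceeds the old value by at least
\[
(n-1)\varepsilon\Lambda^{-q-1}t^{-q}\kappa'(t)-Cr^{-2q}\big(\kappa(t)+\kappa'(t)\big),\qquad t=r/\Lambda .
\]
For large $\Lambda$ this is nonnegative on $1\le t\le3$. It exceeds $C\delta\Lambda^{-q-1}$ on $2\le t\le3$ if $\delta$ is small. For $t\ge3$ its negative part is absorbed by \eqref{slack}.
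\end{proof}

\subsection{Level zero}
Condition (3) is used in the following positive mass theorem.

\begin{lemma}\label{PMT}
Let $(N^{q+1},\hat g)$ be complete, connected, oriented and scalar-flat, with finitely many ends, and assume condition \textup{(3)}. Suppose that on each end $\hat g=e^{2\varphi}g_\cC$ with $\varphi=\mathrm{const}+\frac a2r^{1-q}+o_2(r^{1-q})$. Then $a\ge0$ on each end.
\end{lemma}
\begin{proof}
If $K=\bS^q$, this says that each end of an asymptotically flat manifold with nonnegative scalar curvature has nonnegative mass. That is the positive mass theorem~\cite{SY79a,Sch}, which holds in dimension 8 by~\cite{Sma,Loh}.

Otherwise we follow~\cite{Wit81}. Fix an end and rescale so that its constant is zero. Let $\psi_0$ be a unit parallel spinor on $\cC$. By conformal covariance, $\psi_1=e^{-q\varphi/2}\psi_0$ is harmonic on the end, and $|\nabla\psi_1|=O(r^{-q})$. Extend $\psi_1$ smoothly to $N$, by zero on the other ends.

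Let $\dot H^1$ be the completion of the compactly supported spinors in the norm $\|\nabla\xi\|_{L^2}$. It is a space of spinors by Lemma~\ref{ends}(a) and Kato's inequality. By the Lichnerowicz formula the Dirac operator is an isometry from $\dot H^1$ to $L^2$. It is onto, since a harmonic $L^2$ spinor is parallel and hence zero. So there is a harmonic spinor $\psi=\psi_1+\xi$ with $\xi\in\dot H^1$. The integral of $|\nabla\psi|^2$ minus the squared norm of the Dirac operator applied to $\psi$ does not depend on $\xi$. Therefore
\[
0\le\int_N|\nabla\psi|^2=\lim_{r\to\infty}\frac12\oint\partial_\nu|\psi_1|^2=\frac{q(q-1)}4|K|\,a .\qedhere
\]
\end{proof}

\begin{lemma}\label{levelzero}
Proposition~\ref{BPS} holds for $k=0$.
\end{lemma}
\begin{proof}
Define a vector field $X$ by $\iota_X\Vol_g=G$, so that $P=\frac12|X|^2+|\dv X|$. Its flux through the $i$-th end is $(q-1)|K|Q_i'$, where $|Q_i'|=|Q_i|$. For any function $\zeta$ and either sign,
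\begin{align*}
\tfrac{4p}{p+1}|\nabla\zeta|^2+(R-R_w)\zeta^2&=\tfrac{p+1}p\big|\zeta\nabla w-\tfrac{2p}{p+1}\nabla\zeta\big|^2+2\dv(\zeta^2\nabla w),\\
2|\nabla\zeta|^2+P\zeta^2&\ge\tfrac12|2\nabla\zeta\mp\zeta X|^2\pm\dv(\zeta^2X).
\end{align*}
By \eqref{magic}, $\frac{4p}{p+1}+2$ equals $c_*=\frac{4q}{q-1}$, the constant in the conformal Laplacian of $N$. Suppose $\zeta=\zeta_i+O_1(r^{1-q})$ on the $i$-th end, with $\zeta_i$ constant. Adding the two lines and integrating gives
\begin{equation}\label{key}
\int_N\big(c_*|\nabla\zeta|^2+R\zeta^2\big)\ge\int_N(R_w-P)\zeta^2+(q-1)|K|\sum_i(\pm Q_i'-p\beta_i)\zeta_i^2 .
\end{equation}

In particular, the quadratic form on the left is positive definite on $\dot H^1$. As $R=O_1(r^{-q-3/2})$, it is a compact perturbation of the Dirichlet form, so it is coercive. For any $\zeta_i>0$ we can therefore solve $c_*\Delta\zeta=R\zeta$ with $\zeta\to\zeta_i$. The form vanishes on the negative part of $\zeta$, which has compact support. Hence $\zeta\ge0$, and $\zeta>0$ by the strong maximum principle. By Lemma~\ref{ends}(c),
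\[
\zeta=\zeta_i\big(1+A_ir^{1-q}+o_2(r^{1-q})\big),
\]
and the left side of \eqref{key} equals $-(q-1)|K|c_*\sum A_i\zeta_i^2$.

The metric $\zeta^{4/(q-1)}g$ is scalar-flat. Lemma~\ref{PMT} gives $\alpha_i+\frac4{q-1}A_i\ge0$, that is, $-c_*A_i\le q\alpha_i$. So \eqref{key} implies $\sum_i(\mu_i\mp Q_i')\zeta_i^2\ge0$. Let all but one of the $\zeta_i$ tend to zero.
\end{proof}

\subsection{Minimizing hypersurfaces}
Now let $N$ have level $k\ge1$. We close up its ends at a large radius.

The manifold $K$ bounds an oriented manifold $Z_0$, since $\Omega_7^{SO}=0$ and $K=\bS^4$ when $q=4$. By surgery we may take $Z_0$ simply connected. Extend $g_\cC$ smoothly to
\[
\widehat\cC=\{0<r\le6\}\cup_KZ_0 ,
\]
and put $r=6$ on $Z_0$. Scale $\widehat\cC$ by a large factor $\Lambda$, and let $Z$ be the part where $r\ge r_0$. In each end of $N$, cut off $f_\alpha$ and $f_\beta$ to zero over $5\Lambda\le r\le6\Lambda$, and replace the end by $Z\times T^k$. This gives a closed oriented manifold $\widehat N$ with a metric, a weight and a map $y$ to $T^k$. Nothing is claimed about its curvature where $r>5\Lambda$.

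Let $\Sigma_0$ be a regular level set of $y_k$. We consider integral currents $\Sigma$ which minimize $\int e^w\,dA$ in the homology class of $\Sigma_0$. The class is nonzero, because $\Sigma_0$ meets a $y_k$-circle in an end exactly once.

\begin{lemma}\label{graph}
There are $r_1$ and $C$, independent of $\Lambda$, with the following property for large $\Lambda$. In each $Z\times T^k$, over $\{r\ge r_1\}$, every minimizer is a graph $y_k=u$ of multiplicity one, and
\[
r^i|\nabla^idu|\le Cr^{-(q+1)/2}\qquad(0\le i\le3).
\]
\end{lemma}
\begin{proof}
Let $\omega$ be $e^w$ times the volume form of a slice $\{y_k=\text{const}\}$, pulled back from $Z\times T^{k-1}$ and oriented like $\Sigma_0$. It calibrates the slices. For $\mathcal U\subset Z$ define the excess
\[
\operatorname{Exc}(\mathcal U)=\int_{\Sigma\cap(\mathcal U\times T^k)}(e^w\,dA-\omega)\ge0 .
\]
The projection of $\Sigma$ to $Z\times T^{k-1}$ has degree one, so the integral of $\omega$ over $\Sigma\cap(\mathcal U\times T^k)$ is the same as over a slice. Comparison with $\Sigma_0$ gives $\operatorname{Exc}(Z)\le C_0$, with $C_0$ independent of $\Lambda$.

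There are $\varepsilon_0$ and $r_*$ such that, if a unit ball in $\{r\ge r_*\}$ has excess at most $\varepsilon_0$, then over the concentric ball of half the radius $\Sigma$ is a graph with small gradient. If not, take a sequence of counterexamples with excess tending to $0$ and $r\to\infty$. Their masses are bounded, so a subsequence converges to a minimizing current of zero excess in the flat product of a ball with $T^k$. The limit is a sum of slices with positive multiplicities and has degree one, so it is a single slice. Allard's theorem~\cite{Sim} then gives smooth convergence, a contradiction.

Let $\varepsilon\le\varepsilon_0$. Since $\operatorname{Exc}(Z)\le C_0$, there is $s\in[2r_*,C(\varepsilon)r_*]$ with
\[
\operatorname{Exc}(\{s/2\le r\le4s\})\le\varepsilon .
\]
Over $\{s\le r\le2s\}$, $\Sigma$ is then the graph of a function $u$ with $\int|du|^2\le C\varepsilon$. This function can be taken real-valued, because $\pi_1(K)$ is finite and $du$ is small. If $\bar u$ is its mean, the Poincar\'e inequality gives $\int|u-\bar u|^2\le Cs^2\varepsilon$.

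Over $\{r\ge s\}$, replace $\Sigma$ by the graph of $\bar u+\chi(r/s)(u-\bar u)$. This does not change the homology class, since the codimension one homology of $Z_0\times T^k$ is $H^1(Z_0\times T^k,K\times T^k)=0$. The new graph has excess at most $C\varepsilon$. By minimality, $\operatorname{Exc}(\{r\ge s\})\le C\varepsilon$, with $C$ independent of $s$. Fix $\varepsilon$ so that $C\varepsilon\le\varepsilon_0$. Then $\Sigma$ is a graph with small gradient over all of $\{r\ge2s\}$, and $\int|du|^2\le C$ there.

Finally, $u$ solves the weighted minimal surface equation, which has divergence form and does not involve $u$ undifferentiated. On a ball of radius comparable to $r$ in $Z\times\RR^{k-1}$, the average of $|du|^2$ is at most $Cr^{-q-1}$. Interior estimates at scale $r$ give the stated bounds.
\end{proof}

Identify the graph with a subset of $Z\times T^{k-1}$. For $r_1\le r\le5\Lambda$ its induced metric is the model metric of level $k-1$, with the same $\alpha$ and $\beta$, up to $O_3(r^{-q-1})$. The form $G$ restricts exactly to the model. Let $J$ be the Jacobi operator \eqref{jacobi} of the weighted area. We increase $r_1$ so that Lemma~\ref{ends}(b) applies.

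\begin{lemma}\label{jacobifield}
Let $v>0$ solve $Jv=0$ on the part $\{r>3r_1\}$ of one of these graphs. Then for some constant $c$,
\[
\big\|\log v-\tfrac12f_\beta-c\big\|_\Lambda=o(\Lambda^{1-q})\qquad\text{as }\Lambda\to\infty,
\]
uniformly in $\Sigma$ and $v$.
\end{lemma}
\begin{proof}
The field $\partial_{y_k}$ preserves $g$ and $w$, so its normal component $v_0$ solves $Jv_0=0$. For $r\le5\Lambda$ we have $\log v_0=\frac12f_\beta+\text{const}+O_3(r^{-q-1})$. The ratio $\phi=v/v_0$ satisfies
\[
\dv(e^wv_0^2\nabla\phi)=0 .
\]
Normalize $\phi$ to be $1$ at a fixed point of $Z_0\times T^{k-1}$. By the maximum principle $\min_{r=4r_1}\phi\le1$. By the Harnack inequality, $\phi\le C$ on $\{r=4r_1\}$.

Put $\delta=\Lambda^{1-q}+\max_{r=\Lambda}|\phi-1|$. The maximum principle and the barrier of Lemma~\ref{ends}(b) give
\[
|\phi-1|\le\delta+Cr^{1-q}\qquad\text{for }r\ge4r_1 .
\]
Take any sequence with $\Lambda\to\infty$, lift to $Z\times\RR^{k-1}$, and rescale lengths by $1/\Lambda$. A subsequence of $(\phi-1)/\delta$ converges in $C^2_{\mathrm{loc}}$. The periods shrink to zero, so the limit is a function $\phi_\infty$ on $\widehat\cC$. It is harmonic, vanishes at a point, and satisfies $|\phi_\infty|\le1+Cr^{1-q}$.

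Separate variables near $r=0$. The singular modes other than $r^{1-q}$ are excluded by the bound. The mode $r^{1-q}$ is excluded because the flux through $\partial Z_0$ is zero. So $\phi_\infty$ is bounded, and integration by parts shows that it is constant, hence zero. It follows that $\max_{r=\Lambda}|\phi-1|=o(\delta)$. Thus $\delta\sim\Lambda^{1-q}$ and $\|\phi-1\|_\Lambda=o(\Lambda^{1-q})$.
\end{proof}

We use the following regularity theorem. It is classical in dimension at most 7, where no perturbation is needed, and is due to Smale~\cite{Sma} in dimension 8.

\begin{proposition}[{\cite[Theorem 1.2]{CMS}}]\label{generic}
On a closed oriented manifold of dimension at most $10$, every metric is a $C^\infty$ limit of metrics with the following property. Each nonzero integral homology class of codimension one has an area minimizing representative which is an integer combination of disjoint smooth closed oriented hypersurfaces.
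\end{proposition}

\begin{proof}[Proof of Proposition~\ref{BPS}]
By Lemma~\ref{levelzero} we may assume that $k\ge1$ and that the result holds at level $k-1$. Fix an end of $N$, a number $\varepsilon>0$ and a large $\Lambda$.

The weighted area is the area for the metric $e^{2w/(q+k)}g$. By Proposition~\ref{generic} there are metrics $g_t\to g$ on $\widehat N$ with smooth weighted minimizers $\Sigma_t$ homologous to $\Sigma_0$. Along a subsequence, $\Sigma_t$ converges to a minimizer $\Sigma$ for $g$. By Lemma~\ref{graph} and Allard's theorem, the convergence is smooth with multiplicity one over $\{r\ge2r_1\}$. Let $N_t$ be the component of $\Sigma_t$ which contains the graph in the chosen end. It is two-sided and stable.

There is a function $v_t>0$ on $N_t$ with $Jv_t\ge0$ everywhere and $Jv_t=0$ where $r>3r_1$. Indeed, if the first eigenvalue of $J$ is zero, take the first eigenfunction. Otherwise apply $J^{-1}$ to a nonzero nonnegative function supported in $\{r<3r_1\}$.

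Give $N_t$ the weight $w'=w+\log v_t$. For small $t$, the strict inequality $R_w>P$ holds for $g_t$ on $\{r\le4\Lambda\}$. By Lemma~\ref{descent}, and since $P$ does not increase under restriction, $R_{w'}>P$ on $N_t\cap\{r\le4\Lambda\}$.

On each graph contained in $N_t$, the Harnack inequality shows that suitable multiples of $v_t$ subconverge, as $t\to0$, to a positive Jacobi field on the corresponding part of $\Sigma$. By Lemmas~\ref{graph} and~\ref{jacobifield}, if $\Lambda$ is large and then $t$ is small, $N_t\cap\{r\le4\Lambda\}$ satisfies the hypotheses of Lemma~\ref{glue} at level $k-1$, with the same parameters as $N$.

The manifold which that lemma produces is connected and oriented, and it maps to $T^{k-1}$ by $(y_1,\dots,y_{k-1})$. If $N$ is spin then so is the hypersurface, with the same induced structures on $K$. So we have a brane manifold of level $k-1$, whose chosen end has charge $Q$ and mass $\mu+(n-1)\varepsilon$. By induction $\mu+(n-1)\varepsilon\ge|Q|$, and $\varepsilon$ was arbitrary.
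\end{proof}

\section{Positivity of the energy}\label{sec4}

We now prove the inequality in a form that involves only scalar curvature. The term $|dG|$ in $P$ allows smooth distributions of branes whose tension is at least their charge.

\begin{theorem}\label{positive}
Let $(M,g,G)$ be asymptotically Freund--Rubin, with \textup{(K1)} or \textup{(K2)}, and suppose $R_g\ge P(g,G)$. Then $E(V)\ge0$ for every null $V$.
\end{theorem}

Fix $V$, and choose upper half space coordinates $(x,y)$ with $V=1/x$.

\subsection{A periodic model with two ends}
Let $a=2/m$, so that $1-a=2/(q-1)$. For $c,\varepsilon\ge0$ define, on $\cC$,
\[
\hat g=(1+\varepsilon r^{1-q})^{4/(q-1)}g_\cC,\qquad H=c+\frac{\ell^{q-1}}{r^{q-1}+\varepsilon},
\]
and on $\cC\times\RR^p$ put
\[
b_{c,\varepsilon}=H^{1-a}\hat g+H^{-a}|dy|^2 .
\]
With $x=(\ell/r)^\ell$ we have $b_{0,0}=b$, and in that case $H^{-a/2}=V$. By Lemma~\ref{branemodel}, the pair $(b_{c,\varepsilon},G_0)$ satisfies
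\begin{equation}\label{modelid}
R=P=\tfrac12|G_0|^2,\qquad\Delta H^{-a/2}=\tfrac1m|G_0|^2H^{-a/2}.
\end{equation}

Take $c,\varepsilon>0$ and divide $\RR^p$ by $L\ZZ^p$. The inversion $r\mapsto\varepsilon^{2/(q-1)}/r$ is an isometry of $\hat g$, so the quotient is complete with two ends. On these $H$ tends to $H_1=c$ and $H_2=c+\ell^{q-1}/\varepsilon$. Invert $r$ on the second end, and on the $i$-th end rescale $r$ by $H_i^{1/(q-1)}$. Then $H/H_i=1\pm\ell^{q-1}r^{1-q}+\dots$, with the upper sign for $i=1$, and
\begin{equation}\label{endform}
b_{c,\varepsilon}=(1+\alpha_ir^{1-q})g_\cC+(1+\beta_ir^{1-q})g_{T_i}+o_2(r^{1-q}),
\end{equation}
where
\[
\alpha_i=\pm(1-a)\ell^{q-1}+\tfrac4{q-1}\varepsilon H_i,\qquad\beta_i=\mp a\ell^{q-1},\qquad|Q_i|=\ell^{q-1}.
\]
Since $q(1-a)-pa=1$, the masses are $\mu_i=\pm\ell^{q-1}+\frac{4q}{q-1}\varepsilon H_i$.

Let $\lambda_i$ be the volume of the torus $T_i$ times the limit of $H^{-a/2}$ on the $i$-th end. Then $\lambda_i=L^p/H_i$, and so
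\begin{equation}\label{modelmass}
\sum_{i=1}^2\lambda_i(\mu_i-|Q_i|)\le\tfrac{8q}{q-1}\,\varepsilon L^p .
\end{equation}

We now insert our data into this model. Take $(g_\Lambda,G_\Lambda)$ from Proposition~\ref{cutoff}. Choose $L$ so that the set $\{\rho\le4\Lambda\}\subset\HH^m\times K$ embeds in the quotient. Then choose $c$ and $\varepsilon$ so small that $\varepsilon L^p\le1/\Lambda$, and that $b_{c,\varepsilon}-b$ and $H^{-a/2}-V$ have $C^2$ norm at most $\Lambda^{-2m}$ on this set. Replace the set by $\{\rho\le4\Lambda\}\subset M$, and interpolate between $g_\Lambda=b$ and $b_{c,\varepsilon}$ over $2\Lambda\le\rho\le3\Lambda$. Call the result $(M',g',G')$, and put $M_\Lambda=\{\rho\le3\Lambda\}$.

The coordinates $y$ are real-valued near $\partial M_\Lambda$, so $y/L$ extends to a map $M'\to T^p$. Under (K2) the spin structure extends to $M'$, because the sphere $\bS^p$ is simply connected.

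For the rest of this section, geometric quantities refer to $(g',G')$, and constants are independent of $\Lambda$, $L$, $c$ and $\varepsilon$. Define
\[
\sigma=\big(1-\chi(2\rho/\Lambda)\big)(R-P)\ \text{ on }M_\Lambda,\qquad\sigma=0\ \text{ elsewhere}.
\]
This is a Lipschitz function with $R-P\ge\sigma$ and $|\sigma|\le C\Lambda^{-\tau}$. On its support, $P\ge1$ for large $\Lambda$.

Let $V'>0$ equal $H^{-a/2}$ outside $\{\rho\le2\rho_0\}$, with uniform $C^2$ bounds inside that set. Put $W=|G'|^2/m$. By Proposition~\ref{cutoff} and \eqref{modelid},
\begin{equation}\label{Vprime}
\int V'\sigma\ge-E(V)-o(1),\qquad|\Delta V'-WV'|\le C\rho^{1-\tau}\mathbf 1_{M_\Lambda}.
\end{equation}
We will also use $V'\le C\rho$ on $M_\Lambda$, and
\begin{equation}\label{small}
\Lambda^{-\tau}\int_{M_\Lambda}\rho^{1-\tau}\le C\Lambda^{m-2\tau}=o(1).
\end{equation}

\subsection{Conformal correction}
Put $c_n=4(n-1)/(n-2)$.

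\begin{lemma}\label{solve}
For large $\Lambda$ there is a $C^2$ function $u=e^{(n-2)\theta/4}$ on $M'$, smooth outside a compact set, with
\begin{equation}\label{lich}
c_n\Delta u=u\,(P-P_\theta+\sigma),\qquad|u-1|\le C\Lambda^{-\tau},
\end{equation}
and $u=1+A_ir^{1-q}+o_2(r^{1-q})$ on the $i$-th end. The pair $(e^\theta g',G')$ satisfies $R\ge P$.
\end{lemma}
\begin{proof}
By \eqref{Ptheta}, $P-P_\theta$ has the sign of $\theta$, and $|P-P_\theta|\ge P\,|1-e^{-(q-1)\theta/2}|$. So the constants $\theta=\pm C\Lambda^{-\tau}$ are a supersolution and a subsolution. The right side of the equation is locally Lipschitz. We can therefore solve it on an exhaustion of $M'$, with boundary value $u=1$, between these constants.

On the ends the right side is $O(r^{-2q})$. The barrier of Lemma~\ref{ends}(b) gives $u-1=O(r^{1-q})$, uniformly along the exhaustion. Pass to the limit and apply Lemma~\ref{ends}(c). Finally, $e^\theta$ times the value of $R-P$ for $e^\theta g'$ is
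\[
R-c_n\Delta u/u-P_\theta=R-P-\sigma\ge0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{flux}
As $\Lambda\to\infty$, we have $(q-1)|K|\,c_n\sum_i\lambda_iA_i\le E(V)+o(1)$.
\end{lemma}
\begin{proof}
Put $\phi=u-1$. By \eqref{Ptheta}, $|P_\theta-e^{-(q-1)\theta}P|\le C|\theta|\,|dG'|$. On $M_\Lambda$, both $|dG'|$ and $P-\frac12|G'|^2$ are $O(\rho^{-\tau})$, and elsewhere they vanish. By \eqref{magic}, $\frac{q-1}2|G'|^2\cdot\frac4{n-2}=c_nW$. Hence \eqref{lich} can be written as
\begin{equation}\label{linearized}
c_n(\Delta\phi-W\phi)=\sigma+\mathcal R,
\end{equation}
where $|\mathcal R|\le C\rho^{-\tau}\Lambda^{-\tau}$ on $M_\Lambda$ and $|\mathcal R|\le CW\phi^2$ outside $M_\Lambda$.

Multiply \eqref{linearized} by $V'\phi$ and integrate. The boundary terms vanish, and we get
\[
c_n\int\Big(V'|\nabla\phi|^2+\big(WV'-\tfrac12\Delta V'\big)\phi^2\Big)=-\int V'\phi\,(\sigma+\mathcal R).
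\]
By \eqref{Vprime} and \eqref{small}, the quantity $I=\int V'W\phi^2$ satisfies $I\le o(1)+C\Lambda^{-\tau}I$. So $I=o(1)$, and therefore $\int V'|\mathcal R|=o(1)$.

Now multiply \eqref{linearized} by $V'$ and integrate by parts twice. Using \eqref{Vprime} and \eqref{small} again,
\[
(q-1)|K|\,c_n\sum_i\lambda_iA_i=-c_n\lim\oint V'\partial_\nu\phi=-\int V'\sigma+o(1)\le E(V)+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{positive}]
Suppose $E(V)<0$. The ends of $g''=e^\theta g'$ have the form \eqref{endform}, with masses $\mu_i+c_nA_i$ and charges $Q_i$. By \eqref{modelmass} and Lemma~\ref{flux},
\[
\sum_i\lambda_i\big(\mu_i+c_nA_i-|Q_i|\big)<0
\]
for large $\Lambda$. Fix such a $\Lambda$. Then one end of $g''$ has mass strictly less than the absolute value of its charge.

By Lemma~\ref{ends} there is $v\ge0$ which tends to zero at infinity, with $\Delta_{g''}v<0$ everywhere and $\Delta_{g''}v=-r^{-q-2}$ on the ends. For $\delta>0$, the metric $(1+\delta v)^{4/(n-2)}g''$ satisfies $R>P$. Its ends still have the form \eqref{endform}, and the masses have changed by $O(\delta)$. Approximating the conformal factor in $C^2$ on a compact set, we may assume that the metric is smooth.

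Lemma~\ref{glue}, applied at a very large radius, now produces a brane manifold of level $p$ whose masses are as close as we like to those of $g''$. This contradicts Proposition~\ref{BPS}.
\end{proof}

\section{Data with zero energy}\label{sec5}

Let $(M,g,\Theta,B,D)$ be as in the main theorem. With $B'$ as in Lemma~\ref{algebra}, define
\[
S(\tilde g)=R_{\tilde g}-\tfrac12|G|^2_{\tilde g}-\tfrac12|B'|^2_{\tilde g}
\]
for any metric $\tilde g$. By \eqref{constraints}, $S(g)=|\Theta|^2$ if $q=7$ and $S(g)=|\Theta|^2+\frac12|D|^2$ if $q=4$. By Lemma~\ref{algebra}, $S(\tilde g)\ge0$ implies $R_{\tilde g}\ge P(\tilde g,G)$.

The linearization of $\theta\mapsto e^\theta S(e^\theta g)$ at $\theta=0$ is $(n-1)\cL$, where
\[
\cL=-\Delta+W,\qquad W=\frac{(q-1)|G|^2+3|B'|^2}{2(n-1)}=m+O(\rho^{-\tau}).
\]

\begin{lemma}\label{static}
Suppose $E(V)=0$ for some null $V$. Then $S(g)=0$, and there is a positive function $f=V+O(\rho^{1-\tau})$ with
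\begin{equation}\label{staticeq}
\nabla^2f=f\big(Wg+\Ric-\tfrac12G^2-\tfrac12B'^2\big).
\end{equation}
\end{lemma}
\begin{proof}
We have $\cL V=O(\rho^{1-\tau})$ and $0<\tau-1<m$. Lemma~\ref{hyperbolic} gives a solution of $\cL f=0$ with $f-V\in C^{2,1/2}_{\tau-1}$. It is positive by the maximum principle.

Let $\dot g$ be a symmetric 2-tensor and $\eta$ a function, both smooth and compactly supported. By Lemma~\ref{hyperbolic} and the implicit function theorem, for small $t$ there is $\theta_t\in C^{2,1/2}_\tau$, of norm $O(t)$, such that $g_t=e^{\theta_t}(g+t\dot g)$ satisfies
\[
e^{\theta_t}S(g_t)=(1+t\eta)S(g)\ge0 .
\]
Since $S(g_t)=O(\rho^{-2\tau})$, the pair $(g_t,G)$ is asymptotically Freund--Rubin. By Theorem~\ref{positive} its energy satisfies $E_t(V)\ge0$.

Now $U(V,\theta b)=(n-1)(\theta\,dV-V\,d\theta)$. Because $2\tau>m$, we may replace $V$ by $f$ in the flux of this form at infinity. Green's formula gives
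\[
E_t(V)=(n-1)\int f\,\cL\theta_t=t\int f\big(\eta S(g)-dS_g(\dot g)\big)+O(t^2).
\]
The coefficient of $t$ must vanish for all $\eta$ and $\dot g$. So $S(g)=0$ and
\[
\nabla^2f-(\Delta f)g-f\Ric+\tfrac12f(G^2+B'^2)=0 .
\]
Together with $\Delta f=Wf$, this is \eqref{staticeq}.
\end{proof}

\begin{proof}[Proof of the main theorem]
Lemma~\ref{algebra} and Theorem~\ref{positive} give $E_0\ge\sum\omega_iE_i$ for every unit vector $\omega$. This is the stated inequality.

Suppose $E_0=0$, so that all $E_i$ vanish. By Lemma~\ref{static}, $\Theta=0$, and $D=0$ if $q=4$. Two different null functions give linearly independent positive solutions $f_1,f_2$ of \eqref{staticeq}. The vector field
\[
\xi=f_1\nabla f_2-f_2\nabla f_1
\]
is then a nonzero Killing field. Along one of its orbits $|\xi|$ is constant and
\[
\xi(f_2/f_1)=|\xi|^2/f_1^2 .
\]
So an orbit on which $\xi\ne0$ cannot stay in a compact set.

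Hence there are isometries of $M$, given by the flow of $\xi$, which move a fixed point to infinity. On balls of any fixed radius about the image points, $g-b$ tends to zero. Composing with isometries of $\HH^m$ and passing to a limit, we obtain an isometry from $(M,g)$ onto $(\HH^m\times K,b)$.

In particular $R_g=m^2/2$, so $|G|^2+|B'|^2=m^2$. Take the trace of \eqref{staticeq} along the factor $K$, and let $\Delta_K$ be the Laplacian of that factor. For both values of $q$ we find
\[
\frac{\Delta_Kf_1}{f_1}=\tfrac12\big(q|G|^2-\tr_KG^2\big)+\tfrac12\big(4|B'|^2-\tr_KB'^2\big)+\tfrac13|B'|^2 .
\]
All three terms are nonnegative. Multiplying by $f_1$ and integrating over each fibre shows that they vanish. So $B'=0$, and $G$ is a multiple of $\Vol_K$ of norm $m$. Such a form is invariant under the flow of $\xi$, so the limiting isometry carries $G$ to $G_0$.
\end{proof}

\appendix
\section{Linear equations on the ends}

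\begin{lemma}\label{ends}
Let $N$ be complete and connected, with finitely many ends of level $k$ on which $g=g_\cC+g_T+O_2(r^{1-q})$. Extend $r$ to a positive function on $N$.
\begin{enumerate}
\item[(a)] For compactly supported $\phi$ we have $\int r^{-2}\phi^2\le C\int|\nabla\phi|^2$. In particular, $\Delta$ is an isomorphism from $\dot H^1$ to its dual.
\item[(b)] If $\varpi$ is a positive constant plus $O_1(r^{1-q})$, then for large $r$
\[
\dv\big(\varpi\nabla(r^{1-q}-r^{1/2-q})\big)\le-C^{-1}r^{-q-3/2}.
\]
\item[(c)] If $\phi\to0$ on an end and $\Delta\phi=O_1(r^{-q-3/2})$, then $\phi=Ar^{1-q}+o_2(r^{1-q})$ for some constant $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the Hardy inequality along the rays, combined with the Poincar\'e inequality on a compact set. Part (b) follows from $\Delta_\cC r^s=s(s+q-1)r^{s-2}$, since the errors are $O(r^{-2q})$.

For (c), the barrier in (b) gives $\phi=O(r^{1-q})$. By Schauder estimates on the cover, the functions $s^{q-1}\phi$, with lengths rescaled by $1/s$, subconverge in $C^2_{\mathrm{loc}}$ as $s\to\infty$. Any limit is independent of $y$, harmonic on $\cC$ and bounded by $Cr^{1-q}$. By separation of variables it equals $Ar^{1-q}$. The constant $A$ is determined by the limit of the flux of $\nabla\phi$, which exists because $\Delta\phi$ is integrable.
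\end{proof}

The solutions in $\dot H^1$ used in sections~\ref{sec3} and~\ref{sec4} tend to zero at infinity, by (a) and interior estimates at scale $r$. So part (c) applies to them.

On an asymptotically Freund--Rubin manifold, let $C^{i,1/2}_s=\rho^{-s}C^{i,1/2}$.

\begin{lemma}\label{hyperbolic}
Let $W\ge0$ be bounded in $C^1$, with $W\to m$ at infinity. For $0<s<m$, the map $-\Delta+W\colon C^{2,1/2}_s\to C^{0,1/2}_s$ is an isomorphism.
\end{lemma}
\begin{proof}
Injectivity follows from the maximum principle. Since
\[
(-\Delta_b+m)\rho^{-s}\ge(s+1)(m-s)\rho^{-s},
\]
the function $\rho^{-s}$ is a barrier outside a compact set $M_0$. Given $f\in C^{0,1/2}_s$, the solutions $\phi$ of the Dirichlet problems on an exhaustion satisfy
\[
|\phi|\le C\big(\|f\|+\max_{M_0}|\phi|\big)\rho^{-s}.
\]
If $\max_{M_0}|\phi|$ were unbounded, a normalized limit would be a nonzero decaying element of the kernel. So a subsequence converges to a solution, and Schauder estimates finish the proof.
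\end{proof}

\section{Computation of the curvatures}

For $j\ge1$, the function $R_w$ is the scalar curvature of the $n$-dimensional warped product $g+e^{2w/j}|dz|^2$, where $z\in\RR^j$.

\begin{lemma}\label{conformal}
If $\tilde g=e^\theta g$ and $\tilde w=w+j\theta/2$, then
\begin{equation}\label{confformula}
e^\theta R_{\tilde w}(\tilde g)=R_w-(n-1)\big(\Delta\theta+\langle\nabla w,\nabla\theta\rangle\big)-\tfrac{(n-1)(n-2)}4|\nabla\theta|^2 .
\end{equation}
The model \eqref{model} has $R_w=\frac{(n-1)(2q-1)}4r^{-q-3/2}+O(r^{-2q})$ and $P=O(r^{-2q})$.
\end{lemma}
\begin{proof}
The first formula is the usual conformal change formula for the warped product. For the second, the linearized scalar curvature of the Ricci-flat metric $g_\cC+g_{\RR^p}$ in the direction $f_\alpha g_\cC+f_\beta g_{\RR^p}$ is $-\Delta_\cC(qf_\alpha+pf_\beta)$. This equals $(n-1)\Delta_\cC r^{1/2-q}$, and the quadratic terms are $O(r^{-2q})$. Finally $P=\frac12|G|^2$.
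\end{proof}

Let $\Sigma$ be a two-sided critical point of $\int e^w\,dA$, with unit normal $\nu$ and second fundamental form $\mathrm{II}$. Its mean curvature is $H_\Sigma=-\partial_\nu w$. The second variation is $\int_\Sigma e^wvJv$, where
\begin{equation}\label{jacobi}
Jv=-\Delta_\Sigma v-\langle\nabla^\Sigma w,\nabla v\rangle-\big(\Ric(\nu,\nu)+|\mathrm{II}|^2-\nabla^2w(\nu,\nu)\big)v .
\end{equation}

\begin{lemma}\label{descent}
Suppose $v>0$ and $Jv\ge0$. Give $\Sigma$ the weight $w'=w+\log v$, with $j+1$ in place of $j$. Then $R_{w'}(\Sigma)\ge R_w$ along $\Sigma$.
\end{lemma}
\begin{proof}
Put $z=\log v$. We use the identities
\begin{align*}
R&=R_\Sigma+2\Ric(\nu,\nu)+|\mathrm{II}|^2-H_\Sigma^2,\\
\Delta w&=\Delta_\Sigma w+H_\Sigma\partial_\nu w+\nabla^2w(\nu,\nu).
\end{align*}
With gradients taken along $\Sigma$, they give
\[
R_w+\frac{2Jv}v=R_\Sigma-2\Delta_\Sigma w'-|\nabla w'|^2-|\nabla z|^2-\frac1j\big(|\nabla w|^2+H_\Sigma^2\big)-|\mathrm{II}|^2 .
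\]
For $j=0$ the term with $1/j$ is absent. By the Cauchy--Schwarz inequality, $|\nabla z|^2+\frac1j|\nabla w|^2\ge\frac1{j+1}|\nabla w'|^2$. So the right side is at most $R_{w'}(\Sigma)$.
\end{proof}

\begin{lemma}\label{branemodel}
The identities \eqref{modelid} hold.
\end{lemma}
\begin{proof}
The functions $\Phi=1+\varepsilon r^{1-q}$ and $\Phi H$ are harmonic on $\cC$. So $\hat g$ is scalar-flat and $H$ is $\hat g$-harmonic. Since $\Phi^2r^q\partial_rH=-(q-1)\ell^{q-1}$, we have $G_0=\pm*_{\hat g}dH$. Hence, with respect to $b_{c,\varepsilon}$,
\[
|G_0|^2=H^{a-1}|d\log H|^2_{\hat g}.
\]
The metric $g_1=H^{1-a}\hat g=(H^{1/2})^{4/(q-1)}\hat g$ has scalar curvature $\frac{4q}{q-1}\cdot\frac14|G_0|^2$. The factor $H^{-a}|dy|^2$ adds
\[
-\tfrac{4p}{p+1}H^{1/2}\Delta_{g_1}H^{-1/2}=-\tfrac{4p}{p+1}\cdot\tfrac14|G_0|^2 .
\]
By \eqref{magic} the sum is $\frac12|G_0|^2$. This equals $P$, because $G_0$ is closed and decomposable.

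On functions of $r$, the Laplacian of $b_{c,\varepsilon}$ is $H^{a/2-1}\dv_{\hat g}(H^{a/2}\nabla^{\hat g}\,\cdot\,)$. Applied to $H^{-a/2}$, it gives $-\frac a2H^{a/2-1}\Delta_{\hat g}\log H=\frac1m|G_0|^2H^{-a/2}$.
\end{proof}

\end{document}
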